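\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem*{Known}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\bn}{\mathbf n}
\newcommand{\ba}{\mathbf a}
\newcommand{\bg}{\mathbf g}
\newcommand{\ep}{\epsilon}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}
\title[A power saving for a shifted convolution of degree four]
{A power saving for the shifted convolution of Hecke eigenvalue squares
with $GL(2)$ coefficients}
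\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be cuspidal Hecke eigenforms of level one. We prove that, for an
absolute constant $\delta>0$,
\[
\sum_{n\le X}\lambda_f(n)^2\lambda_g(n+h)\ll_{f,g}X^{1-\delta}
\]
for every integer $h\in[1,X]$. When $\lambda_g$ is replaced by the divisor function
we obtain an asymptotic formula with the same error term. Power savings in such sums
were known for cusp forms on $GL(3)$ and for divisor functions, while for the degree
four Rankin--Selberg coefficients only logarithmic savings were available. We use
Jutila's circle method with factorable moduli. The main step is a sharp mean square
estimate over fractions whose denominators lie in an arithmetic progression.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\noindent Let $f$ and $g$ be cuspidal Hecke eigenforms for $SL_2(\Z)$, holomorphic or
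Maass, with normalized eigenvalues $\lambda_f(n)$ and $\lambda_g(n)$. These numbers
are real, and the Hecke relations give
\begin{equation}\label{factor}
\sum_{n\ge1}\frac{\lambda_f(n)^2}{n^s}=\frac{\zeta(s)L(s,\mathrm{sym}^2f)}{\zeta(2s)},
\end{equation}
where $\mathrm{sym}^2f$ is cuspidal on $GL(3)$ by \cite{GJ}. The method of Rankin
\cite{Ra} and Selberg \cite{Se} yields
\begin{equation}\label{RS2}
\sum_{n\le X}\lambda_f(n)^2=c_fX+O_f(X^{3/5}).
\end{equation}

Suppose that $\nu(n)$ are the coefficients of an $L$-function of degree $k$, and let
$d_k$ be the $k$-fold divisor function. The $GL(k)\times GL(2)$ shifted convolution
problem concerns the sums
\begin{equation}\label{problem}
\sum_{n\le X}\nu(n)\lambda_g(n+h),\qquad \sum_{n\le X}\nu(n)d_2(n+h)
\end{equation}
for an individual shift $h\ne0$. The Cauchy--Schwarz inequality bounds them by
$X^{1+\ep}$, and one wants to evaluate them with an error $O(X^{1-\delta})$.
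For $k=2$ this is classical (see \cite{DI,BH}). For $\nu=d_k$, where all $k$ variables
are smooth, power savings were obtained by Pitt \cite{Pi1,Pi2}, Drappeau \cite{Dr} and
Topacogullari \cite{To}. The first result for a cusp form of higher rank is due to Munshi.

\begin{Known}[\cite{Mu,Xi}]
Let $\lambda(n)$ be the Hecke eigenvalues of a Hecke--Maass cusp form for $SL_3(\Z)$,
let $w\in C_c^\infty(0,\infty)$, and fix $h\ge1$. Then
\[
\sum_n\lambda(n)\lambda_g(n+h)w(n/X)\ll X^{1-\frac1{22}+\ep}.
\]
\end{Known}
\noindent The exponent here is Xi's. The case of $d_2$ was settled by Blomer and Li
\cite{BL} with the saving $\frac1{42}$, which Hu and L\"u \cite{HL} recently raised
to $\frac1{22}$.

Degree four is a threshold. The moduli that occur in \eqref{problem} have size
$X^{1/2}$, and for such moduli a functional equation of degree four takes a sum of
length $X$ to another sum of length $X$. Jiang, L\"u, Thorner and Wang proved the
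following bound.

\begin{Known}[{\cite[Corollary 1.5]{JLTW}}]
Let $\nu(n)$ be the coefficients of a self-dual cuspidal representation of $GL(4)$ over
$\mathbb Q$ that is not a quadratic twist of itself. Then
\[
\sum_{n\le X}\nu(n)d_2(n-1)\ll X(\log\log X)^{3/2}.
\]
\end{Known}
\noindent For $\nu=\lambda_f^2$ with $f$ holomorphic, the leading term $CX\log X$ of the
same sum is given by a general theorem of Timofeev and Tulyaganov \cite{TT}. See
\cite{JL} for an analogue with sums of squares. Walsh \cite{Wa} has recently found the
leading term of $\sum d_k(n)d_l(n+h)$ for all $k$ and $l$, and he notes that his method
should extend to squares of Hecke eigenvalues. It saves a power of $\log X$.

In this paper we save a power of $X$ in both sums \eqref{problem} for
$\nu=\lambda_f^2$. To our knowledge this is the first power saving for an
$L$-function of degree four that has a cuspidal factor of degree at least three.

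\subsection{Main results}
Let $\Pi$ be a cuspidal automorphic representation of $GL(3)$ over $\mathbb Q$ with
trivial central character, unramified at every prime. Write
$L(s,\Pi)=\sum\lambda(n)n^{-s}$. From now on $\nu$ is one of the sequences
\begin{equation}\label{nu}
\nu(n)=\sum_{b\mid n}\lambda(b),\qquad\text{or}\qquad \nu(n)=\lambda_f(n)^2 .
\end{equation}
In the second case we put $\Pi=\mathrm{sym}^2f$. We set $\lambda_g(0)=d_2(0)=0$.

\begin{Th}\label{main}
There is an absolute constant $\delta>0$ with the following property. Uniformly for
integers $h$ with $0<|h|\le X$,
\begin{align}
\sum_{n\le X}\nu(n)\lambda_g(|n+h|)&\ll_{\Pi,g}X^{1-\delta},\label{main1}\\
\sum_{n\le X}\nu(n)d_2(|n+h|)&=\int_0^X\big(C_h\log|x+h|+C_h'\big)\,dx
+O_\Pi(X^{1-\delta}).\label{main2}
\end{align}
\end{Th}
\noindent With $c_q$ the Ramanujan sum and $\gamma_0$ Euler's constant, the
coefficients are
\begin{equation}\label{Ch}
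C_h=\sum_{q\ge1}\frac{c_q(h)R_q}{q\phi(q)},\quad
C_h'=2\sum_{q\ge1}\frac{c_q(h)R_q}{q\phi(q)}(\gamma_0-\log q),\quad
R_q=\mathop{\mathrm{Res}}_{s=1}\sum_{n\ge1}\frac{\nu(n)c_q(n)}{n^s}.
\end{equation}

\begin{Rem}
The theorem is unconditional, and in particular it does not assume the Ramanujan
conjecture. The constant $\delta$ is effective but small, and we have not computed it.
The proof uses the factor $\zeta(s)$ in \eqref{factor}. It does not cover cusp forms
on $GL(4)$, nor $\lambda_{f_1}(n)\lambda_{f_2}(n)$ with $f_1\ne f_2$.
\end{Rem}

\subsection{Sketch of proof}
Opening the convolution leads to sums
\[
\sum_{a\asymp A}\sum_{b\asymp B}\lambda(b)\lambda_g(ab+h),\qquad AB\asymp X .
\]
If $A>X^{1/3+\ep}$, Weil's bound gives cancellation in the sum over $a$. If
$X^\ep<A<X^{1/3-\ep}$, one can remove $\lambda(b)$ by the Cauchy--Schwarz inequality and
estimate a $GL(2)\times GL(2)$ sum, as Pitt does in \cite{Pi2}. We carry out these two
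steps in Section 4, uniformly in $h$. Two ranges are left. When $A\approx1$ we have
Munshi's problem with a dilation. When $A\approx X^{1/3}$ the modulus $b$ lies at the
Selberg--Hooley barrier $X^{2/3}$. This is the gap in Fouvry's work \cite{Fo} on $d_2$ in
progressions, and the results of \cite{FI,GM} inside the gap rely on a suitable
factor of the modulus.

We treat both ranges in Section 5. Following Munshi \cite{Mu}, we apply Jutila's circle
method with moduli $\ell p$, where $\ell$ is a small prime and $p\asymp P$ is a prime
slightly below $X^{1/2}$. At the points $x/p+j/\ell$, the exponential sum of
$\lambda_g(n+h)$ depends on $j$ through a few explicit phases $u_p(j)$, and these
depend only on $p$ modulo $\ell$. If $S$ is the exponential sum of the other sequence,
it is therefore enough to show square-root cancellation in $j$ in
\[
\sum_{p\asymp P}\ \sums_{x\bmod p}\Big|\sums_{j\bmod\ell}u_p(j)
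S\Big(\frac xp+\frac j\ell\Big)\Big|^2 .
\]
The large sieve gives nothing here, because it does not gain from restricting $p$ to one
class modulo $\ell$.

To recover this gain we dualize just one of the variables $a$ and $b$, which makes the
sum shorter than $P^2$ by a fixed power. We then enlarge the set of primes to a full
progression and switch to the complementary divisor, a device used by Hooley \cite{Ho}
and by Conrey, Iwaniec and Soundararajan \cite{CIS}. The diagonal terms gain the factor
$\ell$. For $A\approx X^{1/3}$ the other terms are controlled by a mean square of
$L(s,\Pi\times\chi)$. For $A\approx1$ they are controlled by the following bound.

\begin{Lemma}[{Miller \cite[Theorem 1.1]{Mi}}]\label{miller}
Uniformly in $\alpha\in\R$, we have
$\sum_{n\le x}\lambda(n)e(n\alpha)\ll x^{3/4+\ep}$.
\end{Lemma}
\noindent The factorization \eqref{factor} and Lemma \ref{miller} were combined with the
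circle method by Kim \cite{Ki}, who evaluated $\sum\lambda_f(n)^2\lambda_f(n+h)^2$ for
almost all $h$.

\subsection{Corollary}
The uniformity in $h$ also gives the dual sums.

\begin{Cor}
For every integer $N\ge2$,
\begin{align*}
\sum_{n<N}\lambda_f(n)^2\lambda_g(N-n)&\ll_{f,g}N^{1-\delta},\\
\sum_{n<N}\lambda_f(n)^2d_2(N-n)&=C_{-N}N\log N+(C'_{-N}-C_{-N})N+O_f(N^{1-\delta}).
\end{align*}
\end{Cor}
\begin{proof}
Take $X=N$ and $h=-N$ in Theorem \ref{main}.
\end{proof}

\section{Notation and the circle method}
\subsection{Notation}
We take $X$ large and $0<|h|\le X$. Implied constants may depend on $\Pi$, $g$ and $\ep$,
and the small number $\ep>0$ may change from line to line. Exponents written $O(1)$ are
absolute. A starred sum runs over reduced residues or over primitive characters, and
$\chi^*$ is the primitive character inducing $\chi$. We write $e(x)=e^{2\pi ix}$,
$\widehat w(y)=\int w(x)e(-xy)\,dx$ and $\widetilde w(s)=\int_0^\infty w(x)x^{s-1}dx$.
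For $\chi$ modulo $q$ let $G(\chi,n)=\sum_{a\bmod q}\chi(a)e(an/q)$. A \emph{weight} is
a smooth function supported in $[\frac12,2]$ whose $j$-th derivative is $O_j(1)$ for all $j$.

We collect some standard facts. Let $\Theta$ be the completely multiplicative function
for which $\Theta(p)\ge1$ is the largest modulus of a Satake parameter of $\Pi$ at $p$.
Then $\Theta(n)\le n^{2/5}$ by \cite{LRS}. Also $\Theta(p)\le2+|\lambda(p)|$, since the
parameters are the roots of $z^3-\lambda(p)z^2+\overline{\lambda(p)}z-1$. Hence
Rankin--Selberg theory gives
\begin{equation}\label{RS3}
\sum_{n\le x}|\lambda(n)|^2\ll x,\qquad \sum_{n\le x}|\nu(n)|^2\ll x^{1+\ep},\qquad
\sum_{n\le x}\frac{\Theta(n)^2}{n}\ll x^\ep .
\end{equation}
For a prime $\ell\nmid c$ we also have
\begin{equation}\label{RSAP}
\sum_{n\le x,\ n\equiv c\,(\ell)}|\lambda(n)|^2\ll \frac x\ell+\ell^{O(1)}x^{1/2}.
\end{equation}
To see this, majorize $|\lambda(n)|^2$ by the coefficients of
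$L(s,\Pi\times\widetilde\Pi)$ and smooth the sum. The twists of this $L$-function by
non-principal characters modulo $\ell$ are entire, and one applies the convexity bound
on $\Re s=\frac12$.

For primitive $\chi$ modulo $q$ with $\chi(-1)=\pm1$, the function $L(s,\Pi\times\chi)$
is entire and
\begin{equation}\label{FE}
L(s,\Pi\times\chi)=\varepsilon_\chi^3\,q^{3/2-3s}\gamma_\pm(s)
L(1-s,\widetilde\Pi\times\bar\chi),\qquad \varepsilon_\chi=G(\chi,1)/\sqrt q .
\end{equation}
Here $\gamma_\pm$ depends only on $\Pi$ and the sign. It is holomorphic for
$\Re s<\frac35$ (see \cite{LRS,MS}) and is $O((1+|s|)^{3/2-3\Re s})$ on vertical lines
there. By the approximate functional equation \cite[Theorem 5.3]{IK},
$|L(\frac12+iy,\Pi\times\chi)|$ is bounded in terms of Dirichlet polynomials of length
$(q(1+|y|))^{3/2+\ep}$. The large sieve, its hybrid form \cite{Ga} and \eqref{RS3}
therefore give
\begin{equation}\label{LS1}
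\sum_{q\le F}\ \sums_{\chi\bmod q}\big(|L(s,\chi)|^2+|L(s,\Pi\times\chi)|^2\big)
\ll F^{2+\ep}|s|^2\qquad(\tfrac12\le\Re s\le\tfrac34)
\end{equation}
and, for $F,H,U\ge1$, $z\in\R$ and any complex numbers $\alpha_v$,
\begin{multline}\label{LS2}
\sum_{q\le F}\ \sums_{\chi\bmod q}\int_{-H}^H\Big|L(\tfrac12+iy+iz,\Pi\times\chi)
\sum_{v\le U}\frac{\alpha_v\chi(v)}{v^{1/2+iy}}\Big|^2dy\\
\ll(FHU)^\ep(1+|z|)^2\big(F^2H+(FH)^{3/2}U\big)\sum_v\frac{|\alpha_v|^2}{v}.
\end{multline}

\begin{Lemma}\label{euler}
Let $D\ge1$ and let $\chi$ be a character modulo $q$. Then
\[
\sum_n\frac{\lambda(Dn)\chi(n)}{n^s}=L(s,\Pi\times\chi^*)\mathcal E_1(s),\qquad
\sum_n\frac{\nu(Dn)\chi(n)}{n^s}=L(s,\chi^*)L(s,\Pi\times\chi^*)\mathcal E_2(s).
\]
The functions $\mathcal E_1$ and $\mathcal E_2$ are holomorphic and
$O((Dq)^\ep\Theta(D))$ for $\Re s\ge\frac12$ and $\Re s\ge\frac12+\ep$ respectively.
\end{Lemma}
\begin{proof}
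Let $p\mid Dq$ and $p^j\,\|\,D$. The sequence $\lambda(p^{j+i})$, $i\ge0$, satisfies the
Hecke recurrence and is $O((i+j+1)^2\Theta(p)^{i+j})$. So the factor of $\mathcal E_1$ at
$p$ is a polynomial in $p^{-s}$ of degree at most $3$, with $i$-th coefficient
$O((j+1)^2\Theta(p)^{i+j})$. As $\Theta(p)\le p^{1/2}$, this factor is
$O((j+1)^2\Theta(p)^j)$. The other factors equal $1$. The same argument applies to
$\mathcal E_2$, whose factors at $p\nmid Dq$ are $1$ or $1-\chi(p)^2p^{-2s}$.
\end{proof}
\noindent By Mellin inversion it follows that, for any weight $w$,
\begin{equation}\label{mellin}
\sum_b\lambda(Db)\chi(b)w\Big(\frac{Db}B\Big)\ll(Dq)^\ep\Theta(D)\sqrt{\frac BD}
\int_\R|\widetilde w(\tfrac12+iy)L(\tfrac12+iy,\Pi\times\chi^*)|\,dy .
\end{equation}

\subsection{The circle method}
For a finitely supported sequence $\rho$ put $S_\rho(\alpha)=\sum_m\rho(m)e(m\alpha)$.
For two such sequences and an integer $t\ge1$,
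\begin{equation}\label{circle}
\sum_nK(n)\rho(tn+h)=\int_0^1S_K(-t\alpha)S_\rho(\alpha)e(-h\alpha)\,d\alpha .
\end{equation}
We isolate the only property of the $GL(2)$ sequence that we need. Let
$\bn(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and
$\ba(y)=\mathrm{diag}(y^{1/2},y^{-1/2})$. For a function $\varphi$ on $SL_2(\R)$, let
$\|\varphi\|_{C^2}$ be the largest supremum of a derivative of order at most $2$, taken
with respect to a fixed basis of left-invariant vector fields.

\begin{Def}
A sequence $\rho$ supported on $h<m\le h+X$ is \emph{admissible} if
\[
S_\rho(\alpha)=X^{1/2}\varphi\big(\bn(\alpha)\ba(1/X)\big)
\]
for a smooth function $\varphi$ on $SL_2(\Z)\backslash SL_2(\R)$ with
$\|\varphi\|_{C^2}\le1$.
\end{Def}
\noindent An admissible sequence satisfies
\begin{equation}\label{wilton}
|S_\rho(\alpha)|\le X^{1/2},\qquad \sum_m|\rho(m)|^2\le X .
\end{equation}

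The divisor function becomes admissible once its major arcs are removed. Fix a smooth
$\omega:(0,\infty)\to[0,1]$ that vanishes on $[2,\infty)$ and satisfies
$\omega(y)+\omega(1/y)=1$. For $m\neq0$,
\[
d_2(|m|)=2\sum_{k\mid m}\omega\Big(\frac k{\sqrt{|m|}}\Big)
=\sum_{q\ge1}\frac{c_q(m)}qJ\Big(\frac q{\sqrt{|m|}}\Big),\qquad
J(y)=2\sum_{r\ge1}\frac{\omega(ry)}r .
\]
The Mellin transform of $J$ is $2\zeta(1+s)\widetilde\omega(s)$, and $\widetilde\omega$
is odd. Hence $J$ vanishes for $y\ge2$, and
\begin{equation}\label{J}
J(y)=2\gamma_0-2\log y+O(y),\qquad y^jJ^{(j)}(y)\ll_j1+|\log y| .
\end{equation}
Let $2\le Z\le Y\le X^{1/10}$. We write $d_2(|m|)=d^\flat(m)+d^\sharp(m)$, where the terms
of the sum over $q$ are multiplied by $\omega(qY/\sqrt X)$ in $d^\flat$ and by
$1-\omega(qY/\sqrt X)$ in $d^\sharp$.

Choose a smooth function $V:\R\to[0,1]$ supported in $I=[h/X,1+h/X]$ with
$V^{(j)}\ll_jZ^j$. We require that $V$ vanish within distance $1/Z$ of the points
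$0$, $h/X$, $1+h/X$, and equal $1$ at the points of $I$ at distance more than $2/Z$ from
all three.

\begin{Lemma}\label{adm}
The sequences $\lambda_g(|m|)V(m/X)$ and $d^\sharp(m)V(m/X)$ are multiples of admissible
sequences, by factors $\ll Z^{O(1)}$ and $\ll Y^{O(1)}$ respectively.
\end{Lemma}
\begin{proof}
We use the Kirillov model of the representation generated by $g$
(see \cite[Section 2]{BH}). For each $W\in C_c^\infty(0,\infty)$ it provides a smooth vector
$\varphi$ with
\[
\varphi(\bn(\alpha)\ba(y))=\sum_{m\ge1}\lambda_g(m)m^{-1/2}W(my)e(m\alpha).
\]
Since $\varphi$ is cuspidal, $\|\varphi\|_{C^2}$ is bounded by an $L^2$-Sobolev norm of
fixed order. In the model $L^2(\R^\times,dy/|y|)$ the Lie algebra acts by differential
operators with coefficients in $\mathbb C[y,1/y]$. So for $W(y)=y^{1/2}V(\pm y)$ this norm
is $\ll Z^{O(1)}$. The upper sign gives the terms $m>0$. The lower sign gives the terms
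$m<0$ after complex conjugation.

For $d^\sharp$, Poisson summation in $m$ gives the required identity with
$\varphi(\bg)=\sum_{\mathbf v}\Phi(\mathbf v\bg)$. Here $\mathbf v$ runs over the primitive
row vectors in $\Z^2$, and
\[
\Phi(y,z)=\frac{1-\omega(Yy)}y\int_\R V(u)J\Big(\frac y{\sqrt{|u|}}\Big)
e\Big(\frac{uz}y\Big)du
\]
for $y>0$, while $\Phi(y,z)=0$ for $y\le0$. The function $\Phi$ is supported on
$1/(2Y)\le y\le3$, and its derivatives of order at most $2$ are
$\ll Y^{O(1)}(1+|z|)^{-10}$. A unimodular lattice has $O(R^2)$ primitive vectors of length
at most $R$, uniformly in the lattice and in $R\ge1$. Hence $\|\varphi\|_{C^2}\ll Y^{O(1)}$.
\end{proof}

The theorem now reduces to two propositions. The first is proved in Section 3 and the
second in Sections 4 and 5.

\begin{Prop}[Major arc estimate]\label{major}
We have $C_h,C_h'\ll X^\ep$ and
\[
\sum_n\nu(n)d^\flat(n+h)V\Big(\frac{n+h}X\Big)
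=\int_0^XV\Big(\frac{x+h}X\Big)\big(C_h\log|x+h|+C_h'\big)dx
+O\Big(\frac{Z^{O(1)}X^{1+\ep}}Y\Big).
\]
\end{Prop}

\begin{Prop}[Minor arc estimate]\label{minor}
There is an absolute $\delta_0>0$ such that
\[
\sum_n\nu(n)\rho(n+h)\ll X^{1-\delta_0}
\]
for every admissible sequence $\rho$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{main} assuming Propositions \ref{major} and \ref{minor}]
By the Cauchy--Schwarz inequality, \eqref{RS3} and \eqref{RS2} for $g$, inserting the
factor $V((n+h)/X)$ changes the sums in \eqref{main1} and \eqref{main2} by
$O(X^{1+\ep}Z^{-1/2})$. The same is true of the integral in \eqref{main2}. By Lemma
\ref{adm} and the two propositions, the total error in either statement is
\[
\ll X^{1+\ep}Z^{-1/2}+Z^{O(1)}X^{1+\ep}Y^{-1}+Y^{O(1)}X^{1-\delta_0}.
\]
Take $Y$ to be a large absolute power of $Z$, and $Z$ a small absolute power of $X$.
\end{proof}

\section{Major arc estimates}
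\noindent In this section we expand the Ramanujan sums in $d^\flat$ into Dirichlet
characters. The principal characters produce the main term.

\begin{proof}[Proof of Proposition \ref{major}]
Put $V_q(x)=V((x+h)/X)J(q/\sqrt{|x+h|})$. By \eqref{J},
$\widetilde V_q(s)\ll Z^{O(1)}X^{\Re s+\ep}|s|^{-10}$ for $\frac12\le\Re s\le2$. Since
$\phi(q)c_q(n+h)=\sum_\chi G(\chi,h)G(\bar\chi,n)$, our sum equals
\begin{equation}\label{maj1}
\sum_q\frac{\omega(qY/\sqrt X)}{q\phi(q)}\sum_{\chi\bmod q}\frac{G(\chi,h)}{2\pi i}
\int_{(2)}\widetilde V_q(s)\sum_n\frac{\nu(n)G(\bar\chi,n)}{n^s}\,ds .
\end{equation}
If $\chi$ has conductor $q^*$ and $q=q^*r$, then
\[
G(\chi,n)=G(\chi^*,1)\sum_{D\mid(n,r)}D\,\mu(r/D)\chi^*(r/D)\,\overline{\chi^*}(n/D).
\]
Thus $G(\chi,h)\ll q^\ep r\sqrt{q^*}$. By Lemma \ref{euler}, the Dirichlet series in
\eqref{maj1} continues to the line $\Re s=\frac12+\ep$, where it is
\[
\ll q^\ep r^{9/10}\sqrt{q^*}\,|L(s,\chi^*)L(s,\Pi\times\chi^*)| .
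\]
The only possible pole is at $s=1$ for principal $\chi$, with residue
$R_q\ll q^{2/5+\ep}$.

We move the contour to this line. By \eqref{LS1} the integrals contribute
\[
\ll Z^{O(1)}X^{1/2+\ep}\sum_rr^{-1/10}\sum_{q^*\le2\sqrt X/(rY)}\frac1{q^*}
\sums_{\chi\bmod q^*}\int\frac{|L(s,\chi)L(s,\Pi\times\chi)|}{|s|^{10}}|ds|
\ll\frac{Z^{O(1)}X^{1+\ep}}Y .
\]
The residues contribute
\[
\sum_q\omega(qY/\sqrt X)\frac{c_q(h)R_q}{q\phi(q)}\int_0^XV_q(x)\,dx .
\]
We have $|c_q(h)|\le(h,q)$ and
$\sum_{q\ge Q_1}(h,q)q^{-8/5+\ep}\ll X^\ep Q_1^{-1/2}$. Hence $C_h,C_h'\ll X^\ep$, and the
terms $q>X^{1/4}$ contribute $O(X^{7/8+\ep})$, both here and in the asserted main term.
For $q\le X^{1/4}$ the factor $\omega$ equals $1$, and \eqref{J} gives
\[
V_q(x)=V\Big(\frac{x+h}X\Big)\big(\log|x+h|+2\gamma_0-2\log q+O(ZX^{-1/4})\big).
\]
Comparing with \eqref{Ch} and recalling that $Y\le X^{1/10}$ completes the proof.
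\end{proof}

\section{Type I and Type II estimates}
\noindent From now on $\rho$ is admissible. In this section we prove Proposition
\ref{minor}, apart from the two ranges described in Subsection 1.2.

\subsection{The Type I estimate}
\begin{Lemma}\label{cusp}
Let $q\ge1$ and $|\theta|\le1/X$. There are numbers $\kappa_r(q,\theta)$ such that, for
$(a,q)=1$,
\[
S_\rho\Big(\frac aq+\theta\Big)=X^{1/2}\sum_{r\in\Z}\kappa_r(q,\theta)
e\Big(\frac{r\bar a}q\Big),\qquad
\sum_r\Big(1+\frac{|r|X}{q^2}\Big)^4|\kappa_r(q,\theta)|^2\ll1 .
\]
\end{Lemma}
\begin{proof}
Let $\mathbf w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and
$\gamma=\left(\begin{smallmatrix}\bar a&*\\-q&a\end{smallmatrix}\right)\in SL_2(\Z)$. Then
\[
\gamma\,\bn(a/q+\theta)\ba(1/X)=\bn(-\bar a/q)\,\ba(X/q^2)\,\mathbf w\,\bn(X\theta).
\]
The function $x\mapsto\varphi(\bn(-x)\ba(X/q^2)\mathbf w\bn(X\theta))$ has period $1$, and
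its $j$-th derivative is $O((q^2/X)^j)$ for $j\le2$. Expand it in a Fourier series and
apply Parseval's identity.
\end{proof}

\begin{Lemma}\label{typeI}
For $k\ge1$ we have
\[
\sum_{m\equiv h\,(k)}\rho(m)\ll k^\ep\Big(X^{1/2}\frac{(h,k)}k+k^{1/2}\Big).
\]
\end{Lemma}
\begin{proof}
By Lemma \ref{cusp} the sum equals
$X^{1/2}k^{-1}\sum_{q\mid k}\sum_r\kappa_r(q,0)S(-h,r;q)$. The Kloosterman sum is at most
$(h,q)$ in modulus for $r=0$, and is $O(q^{1/2+\ep}(r,q)^{1/2})$ otherwise by Weil's bound.
By the Cauchy--Schwarz inequality,
\[
\Big(\sum_{r\ne0}(r,q)^{1/2}|\kappa_r(q,0)|\Big)^2
\ll\sum_{r\ne0}(r,q)\Big(1+\frac{|r|X}{q^2}\Big)^{-4}\ll\frac{q^{2+\ep}}X .\qedhere
\]
\end{proof}

\subsection{The Type II estimate}
We first bound a Fourier coefficient by the classical method of Poincar\'e series. The
bound is uniform in the frequency, and this gives the uniformity in $h$.

\begin{Lemma}\label{horo}
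Let $d\mid N$, and let $\Gamma'$ consist of the matrices in $\Gamma_0(N)$ with upper left
entry $\equiv\pm1\pmod d$. Let $F$ be a smooth function on $\Gamma'\backslash SL_2(\R)$.
For any integer $k\ne0$ and $T\ge1$,
\[
\int_0^1F(\bn(x)\ba(1/T))e(-kx)\,dx\ll\|F\|_{C^2}(|k|NT)^\ep d^{1/2}
\Big(\frac{N^{1/2}}{T^{1/2}}+\frac{(k,N)^{1/4}}{T^{1/4}}\Big).
\]
\end{Lemma}
\begin{proof}
Let $W(\bg)=\int_0^1F(\bn(x)\bg)e(-kx)\,dx$ and $\Gamma_\infty=\pm\bn(\Z)$. Let
$\mathcal R$ be the set of $\bg$ with $1/(2T)\le\Im(\bg i)\le2/T$, so that
$\Gamma_\infty\backslash\mathcal R$ has volume $\asymp T$. Put $\Psi=W/|W|$ on the part of
$\mathcal R$ where $W\ne0$, and $\Psi=0$ elsewhere. Let
$\mathcal P(\bg)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma'}\Psi(\gamma\bg)$. The group
$\Gamma'$ has index $O(N^{1+\ep}d)$, so unfolding gives
\[
\int_{\Gamma_\infty\backslash\mathcal R}|W|=\langle F,\mathcal P\rangle
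\ll\|F\|_\infty(N^{1+\ep}d)^{1/2}\|\mathcal P\|_2 .
\]
We have $\Psi(\bn(x)\bg)=e(kx)\Psi(\bg)$. Unfolding again and grouping the terms into
double cosets, we find
\[
\|\mathcal P\|_2^2\ll T+\sum_{c\ge1,\ N\mid c}
\bigg|\sums_{\substack{x\bmod c\\x\equiv\pm1\,(d)}}e\Big(\frac{k(x+\bar x)}c\Big)\bigg|
\int_{SL_2(\R)}\Big|\Psi\Big(\begin{pmatrix}0&-1/c\\c&0\end{pmatrix}\bg\Big)
\Psi(\bg)\Big|\,d\bg .
\]
On the support of the integrand, $z=\bg i$ satisfies $\Im z\asymp1/T$ and $|z|\asymp1/c$.
So the integral is $O(T/c)$, and it vanishes unless $c\ll T$. Detecting the congruence by
additive characters expresses the sum over $x$ through the sums $S(k+jc/d,k;c)$. It is
therefore $O(c^{1/2+\ep}(k,c)^{1/2})$, and
\[
\|\mathcal P\|_2^2\ll(|k|T)^\ep\,T\big(1+(k,N)^{1/2}T^{1/2}/N\big).
\]
This proves the asserted bound, with $\|F\|_\infty$, for the mean of
$|W(\ba(1/T)\ba(y)\mathbf k)|$ over $\frac12\le y\le2$ and $\mathbf k\in SO(2)$. Apply
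this to the derivatives of $F$ of order at most $2$. A function on a rectangle is bounded
by the $L^1$ norms of its derivatives of order at most $2$, and the lemma follows.
\end{proof}

\begin{Lemma}\label{typeII}
Let $A\le X^{1/3}$ and $1\le D<A/2$. Let $|\alpha_a|\le1$ be supported on $[A/2,2A]$, and
let $\beta_b$ be arbitrary. Then
\[
\Big|\sum_{a,b}\alpha_a\beta_b\,\rho(ab+h)\Big|^2
\ll X^{1+\ep}A\Big(\frac1D+D^2\Big(\frac{A^3}X\Big)^{1/4}\Big)\sum_b|\beta_b|^2 .
\]
\end{Lemma}
\begin{proof}
By the Cauchy--Schwarz inequality it suffices to bound $\sum_{a,a'}|C(a,a')|$, where
\[
C(a,a')=\sum_{b\in\Z}\rho(ab+h)\overline{\rho(a'b+h)} .
\]
For each $a$ there are $O(X^\ep A/D)$ values of $a'$ with $(a,a')>D$. By \eqref{wilton},
$\sum_{a,b}|\rho(ab+h)|^2\ll X^{1+\ep}$. So these pairs contribute $O(X^{1+\ep}A/D)$.

Now let $d=(a,a')\le D$, so that $a\ne a'$. Write $a=da_1$ and $a'=da_1'$, choose integers
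$s,s'$ with $sa_1+s'a_1'=1$, and put $k=h(a_1'-a_1)\ne0$. The solutions of
$a_1'm-a_1m'=k$ are $m=a_1u+h$, $m'=a_1'u+h$ with $u\in\Z$, and then $u=s(m-h)+s'(m'-h)$.
Detecting the condition $d\mid u$ gives
\[
|C(a,a')|\le\max_{j\bmod d}\Big|\int_0^1S_\rho\Big(a_1'x+\frac{js}d\Big)
\overline{S_\rho\Big(a_1x-\frac{js'}d\Big)}e(-kx)\,dx\Big| .
\]
With $T=AX/d$, the product of the two exponential sums is $XF(\bn(x)\ba(1/T))$, where
\[
F(\bg)=\varphi\big(\bn(js/d)\ba(a_1')\,\bg\,\ba(A/a')\big)\,
\overline{\varphi\big(\bn(-js'/d)\ba(a_1)\,\bg\,\ba(A/a)\big)} .
\]
Clearly $\|F\|_{C^2}\ll1$.

Take $N=aa'$ in Lemma \ref{horo}. Conjugating $\gamma\in\Gamma'$ by $\ba(a_1)$ or
$\ba(a_1')$ gives an integral matrix. Its lower left entry is divisible by $d^2$ and its
diagonal entries are congruent modulo $d$, so it stays integral after conjugation by any
element of $\bn(d^{-1}\Z)$. Hence $F$ is $\Gamma'$-invariant, and
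\[
C(a,a')\ll X^\ep d\,\big((AX)^{1/2}+(k,N)^{1/4}X^{3/4}A^{-1/4}\big).
\]
Finally $(k,N)\le d^2(h,a)(h,a')$, because $a_1'-a_1$ is coprime to $a_1a_1'$. Summing over
$a$ and $a'$ gives $O(X^{1+\ep}AD^2(A^3/X)^{1/4})$.
\end{proof}

\subsection{Combinatorial decomposition}
Let $\eta>0$ be a sufficiently small absolute constant, and put $\cL=X^\eta$. Given weights
$w_1,w_2$, write $\beta_b=\lambda(b)w_2(b/B)$. The two remaining ranges correspond to the
following sequences:
\begin{align}
K(n)&=\beta_n, &&X/\cL\le B\le4X;\tag{K1}\label{K1}\\
K(n)&=\sum_{ab=n}w_1(a/A)\beta_b, &&X/\cL\le AB\le4X,\quad
X^{5/16}\le A\le4X^{3/8}.\tag{K2}\label{K2}
\end{align}
In case \eqref{K1} we set $A=1$.

\begin{Prop}\label{critical}
Let $K$ be as in \eqref{K1} or \eqref{K2}. If $1\le t\le\cL^{1/4}$ and $tAB\le4X$, then
\[
\sum_nK(n)\rho(tn+h)\ll X^{1+\ep}\cL^{-1/6}.
\]
\end{Prop}

\begin{proof}[Proof of Proposition \ref{minor} assuming Proposition \ref{critical}]
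We claim that
\begin{equation}\label{claim}
\sum_{a,b\ge1}\lambda(b)\rho(tab+h)\ll X^{1+\ep}\cL^{-1/24}
\qquad(1\le t\le\cL^{1/100}).
\end{equation}
Localize $b$ by a dyadic partition of unity $w(b/B)$. If $B\le X^{5/8}$, the sum over $a$
is the sum in Lemma \ref{typeI} with $k=tb$. By \eqref{RS3} the contribution is
\[
\ll X^\ep\big((XB)^{1/2}+t^{1/2}B^{3/2}\big)\ll\cL X^{15/16+\ep}.
\]
If $B>X^{5/8}$, localize $a$ by $w(a/A)$ as well. The sum is empty unless $tAB\le4X$, and
then $A\le4X^{3/8}$. If $AB\le X\cL^{-1/2}$, the Cauchy--Schwarz inequality and
\eqref{wilton} give $O(X^{1+\ep}\cL^{-1/4})$. Otherwise there are three cases.
\begin{itemize}
\item If $A\le\cL^{1/12}$, we apply Proposition \ref{critical} to \eqref{K1} for each $a$,
with $ta$ in place of $t$. The total is $O(X^{1+\ep}\cL^{-1/12})$.
\item If $\cL^{1/12}<A<X^{5/16}$, we apply Lemma \ref{typeII} to the variables $a$ and $tb$
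with $D=\frac12\cL^{1/12}$. This gives
$O(X^{1+\ep}(\cL^{-1/24}+\cL^{1/12}X^{-1/128}))$.
\item If $A\ge X^{5/16}$, we apply Proposition \ref{critical} to \eqref{K2}.
\end{itemize}
This proves \eqref{claim}, and the case $t=1$ settles the first sequence in \eqref{nu}.

For the second sequence, \eqref{factor} gives
$\lambda_f(n)^2=\sum_{k^2ab=n}\mu(k)\lambda(b)$. For each $k\le\cL^{1/200}$ we use
\eqref{claim} with $t=k^2$. By \eqref{RS3} and the divisor bound, the terms with larger $k$
form a sequence whose squared $\ell^2$ norm on $[1,X]$ is $O(X^{1+\ep}\cL^{-1/200})$. By
\eqref{wilton} they contribute $O(X^{1+\ep}\cL^{-1/400})$.
\end{proof}

\section{The mean square estimate}
\noindent In this section we prove Proposition \ref{critical}. Put
\[
P=X^{1/2}\cL^{-5/6},\qquad Q=\cL P=X^{1/2}\cL^{1/6}.
\]
The letter $\ell$ denotes a prime in $[\cL,2\cL]$, and $p$ runs over the primes in $[P,2P]$.

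\begin{Prop}\label{variance}
Let $K$ be as in \eqref{K1} or \eqref{K2}, and fix $\ell$. For each reduced class $c$ modulo
$\ell$, let $u_c$ be a function on $(\Z/\ell\Z)^\times$ with $|u_c(j)|\le1$ and
$|\sum_ju_c(j)|\le2\sqrt\ell$. Then
\[
\cV:=\sum_p\ \sums_{x\bmod p}\Big|\sums_{j\bmod\ell}u_p(j)
S_K\Big(\frac xp+\frac j\ell\Big)\Big|^2\ll X^{1+\ep}\cL P^2 .
\]
\end{Prop}

\begin{proof}[Proof of Proposition \ref{critical} assuming Proposition \ref{variance}]
Let $\mathcal Q$ be the set of products $\ell p$ with $\ell\nmid h$, and let
$\Phi_{\mathcal Q}=\sum_{q\in\mathcal Q}\phi(q)\gg Q^2X^{-\ep}$. Define a function on
$\R/\Z$ by
\[
\mathcal I(\alpha)=\frac X{2\Phi_{\mathcal Q}}\sum_{q\in\mathcal Q}\ \sums_{a\bmod q}
\mathbf 1_{\|\alpha-a/q\|\le1/X}.
\]
Jutila's lemma (\cite{Ju}, see also \cite{Mu}) gives
\[
\int_0^1|1-\mathcal I(\alpha)|^2d\alpha\ll\frac{XQ^{2+\ep}}{\Phi_{\mathcal Q}^2}
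\ll X^\ep\cL^{-1/3}.
\]
By \eqref{wilton} and \eqref{RS3}, inserting $\mathcal I$ in \eqref{circle} causes an error
$O(X^{1+\ep}\cL^{-1/6})$. By Lemma \ref{cusp}, what remains is
\begin{equation}\label{jut}
\ll\frac{X^{1/2+\ep}}{Q^2}\sup_{|\theta|\le1/X}\sum_r\Big(1+\frac{|r|}{\cL^{1/3}}\Big)^{-2}
\sum_{q\in\mathcal Q}\Big|\sums_{a\bmod q}e\Big(\frac{r\bar a-ha}q\Big)
S_K\Big(-\frac{ta}q-t\theta\Big)\Big| .
\end{equation}
Since $|t\theta|AB\le4$, we can expand $e(-t\theta n)$ in its Taylor series. This replaces
$w_1(y)$ and $w_2(y)$ by $(y/4)^kw_1(y)$ and $(y/4)^kw_2(y)$, which are weights uniformly in
$k$, and the coefficients have bounded $\ell^1$ norm. So we may assume that $\theta=0$.

For $q=\ell p$ write $-ta\equiv x\ell+jp\pmod q$. Then $e((r\bar a-ha)/q)$ is the product of
a unimodular factor independent of $j$ and $u_p(j)$, where
\[
u_c(j)=e\Big(\frac{h\bar tj-rt\,\overline{jc^2}}\ell\Big).
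\]
As $\ell\nmid h$, Weil's bound gives $|\sum_ju_c(j)|\le2\sqrt\ell$. We apply the
Cauchy--Schwarz inequality in $p$ and $x$, and sum trivially over $r$ and $\ell$. Then
\eqref{jut} is
\[
\ll X^{1/2+\ep}Q^{-2}\cdot\cL^{1/3}\cdot\cL\cdot P\cdot(X\cL P^2)^{1/2}
=X^{1+\ep}\cL^{-1/6}.\qedhere
\]
\end{proof}

\subsection{The complementary divisor}
Fix a smooth function $\Omega\ge0$, supported in $[\frac12,3]$, with $\Omega\ge1$ on $[1,2]$.
Given an integer $\mathfrak m\ge1$ and reals $N,P'\ge1$, define
\[
\cN(T)=\sum_{0<|r|\le4N/P'}\frac1{\mathfrak m|r|}\sum_{x\bmod\mathfrak mr}
\int_\R|\widehat\Omega(y)|\,\Big|T\Big(\frac x{\mathfrak mr}+\frac y{rP'}\Big)\Big|^2dy
\]
for a function $T$ of period $1$. This quantity does not change when $T$ is translated by a
multiple of $1/\mathfrak m$.

\begin{Lemma}\label{switch}
Let $\xi$ and $\xi'$ be supported on $|n|\le N$. For any integer $c$,
\[
\Big|\sum_{k\equiv c\,(\mathfrak m)}\Omega\Big(\frac k{P'}\Big)
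\sum_{\substack{n\equiv n'\,(k)\\n\ne n'}}\xi_n\overline{\xi'_{n'}}\Big|^2
\le\cN(S_\xi)\,\cN(S_{\xi'}).
\]
\end{Lemma}
\begin{proof}
Write $n-n'=kr$, so that $0<|r|\le4N/P'$. The conditions on $k$ become
$n-n'\equiv cr\pmod{\mathfrak mr}$, and the weight becomes $\Omega((n-n')/(rP'))$. This
weight vanishes when $n=n'$, so the condition $n\ne n'$ can be dropped. Detect the congruence
by additive characters, apply Fourier inversion to $\Omega$, and use the Cauchy--Schwarz
inequality.
\end{proof}

\begin{Lemma}\label{meansq}
Let $\mathfrak m,P',U,B,D$ lie in $[1,X^2]$, with $D$ an integer, and let $N=2UB$. For a
weight $w$ and complex numbers $\alpha_v$, put
\[
T(\theta)=\sum_{0<|v|\le U}\sum_b\alpha_v\lambda(Db)w(b/B)e(vb\theta).
\]
Then, with $E=\mathfrak mN/P'$,
\[
\cN(T)\ll X^\ep\Theta(D)^2N\big(E+E^{1/2}U\big)\sum_v\frac{|\alpha_v|^2}{|v|}.
\]
\end{Lemma}
\begin{proof}
The two signs of $v$ are treated alike, so we assume that $v>0$. The range $|y|>X^\ep$ in
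$\cN(T)$ is negligible. For a dyadic range $R\le|r|<2R$ put $F=2\mathfrak mR$ and
$H=4X^\ep N/(RP')\ge1$. Then $F\ll E$ and $FH\ll X^\ep E$. This range contributes
$O(X^\ep N\mathcal M/H)$, where
\[
\mathcal M=\sum_{q\le F}\frac1q\sum_{x\bmod q}\int_{|\theta|\le H/N}
\Big|T\Big(\frac xq+\theta\Big)\Big|^2d\theta .
\]
It is therefore enough to show that
\begin{equation}\label{Mgoal}
\mathcal M\ll X^\ep\Theta(D)^2\big(FH+F^{1/2}H^{3/2}U\big)\sum_v\frac{|\alpha_v|^2}v .
\end{equation}

We first note that
\begin{equation}\label{planch}
\int_{|\theta|\le H/N}\Big|\sum_{1\le n\le N}\xi_ne(n\theta)\Big|^2d\theta
\ll\int_\R\Big|\sum_{n}\frac{\xi_n}{n^{1/2+iy}}\Big|^2\Big(1+\frac{|y|}H\Big)^{-10}dy .
\end{equation}
Indeed, let $\Psi_\pm(x)=e(\pm x)\omega(x/2H)$, so that $\Psi_\pm(n\theta)=e(\pm n\theta)$ for
$0<\theta\le H/N$. We have $\widetilde\Psi_\pm(\frac12+iy)\ll(1+|y|/H)^{-5}$, by the second
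derivative test where $x\asymp|y|$ and by partial integration elsewhere. Now \eqref{planch}
follows from the Mellin--Plancherel formula for the function
$\theta\mapsto\sum_n\xi_n\Psi_\pm(n\theta)$.

Next we sort the residue classes modulo $q$ by their greatest common divisor $d$ with $q$.
Orthogonality gives
\[
\frac1q\sum_{x\bmod q}\Big|T\Big(\frac xq+\theta\Big)\Big|^2
=\sum_{d\mid q}\frac1{\phi(q/d)}\sum_{\chi\bmod q/d}
\Big|\sum_{d\mid vb}\alpha_v\lambda(Db)w\Big(\frac bB\Big)\chi\Big(\frac{vb}d\Big)
e(vb\theta)\Big|^2 .
\]
Apply \eqref{planch}, and split the sum according to $d_1=(v,d)$. With $s=\frac12+iy$, the
Dirichlet polynomial that arises is
\[
d^{-s}\sum_{d_1d_2=d}\Big(\sum_{(v,d_2)=1}\frac{\alpha_{d_1v}\chi(v)}{v^s}\Big)
\Big(\sum_b\frac{\lambda(Dd_2b)\chi(b)}{b^s}w\Big(\frac{d_2b}B\Big)\Big).
\]
By Lemma \ref{euler} the last factor is
\[
\ll X^\ep\Theta(Dd_2)\int_\R|\widetilde w(iz)L(s+iz,\Pi\times\chi^*)|\,dz .
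\]
Write $q=d_1d_2d_3q^*$, where $q^*$ is the conductor of $\chi$. The first factor then equals
$\sum_{(v,d_2d_3)=1}\alpha_{d_1v}\chi^*(v)v^{-s}$. For fixed $d_1,d_2,d_3$ we apply
\eqref{LS2} on dyadic ranges of $q^*$ and $y$. This gives
\[
\mathcal M\ll X^\ep\Theta(D)^2\big(FH+F^{1/2}H^{3/2}U\big)
\sum_{d_1,d_2,d_3\le F}\frac{\Theta(d_2)^2}{d_2d_3}\sum_v\frac{|\alpha_{d_1v}|^2}{d_1v},
\]
and \eqref{Mgoal} follows from \eqref{RS3} and the divisor bound.
\end{proof}

Since $X\cL P^2=X^2\cL^{-2/3}$ and $\eta$ is small, any contribution to $\cV$ of size
$\cL^{O(1)}X^{2-1/32+\ep}$ is acceptable in the next two subsections.

\subsection{Proof of Proposition \ref{variance} for (K1)}
Expanding $u_c$ in characters $\psi$ modulo $\ell$ gives
\[
\sums_{j\bmod\ell}u_c(j)e\Big(\frac{jb}\ell\Big)
=\varkappa_c\,c_\ell(b)+\sum_{\psi\ne\psi_0}\varkappa_{c,\psi}\psi(b),\qquad
\varkappa_c\ll\ell^{-1/2},\quad\sum_{\psi\neq\psi_0}|\varkappa_{c,\psi}|^2\le\ell .
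\]
For any coefficients $z_b$ we also have
\begin{equation}\label{parsp}
\sums_{x\bmod p}\Big|\sum_bz_be\Big(\frac{xb}p\Big)\Big|^2
=\frac1{p-1}\Big|\sum_bz_bc_p(b)\Big|^2
+\frac p{p-1}\sums_{\chi\bmod p}\Big|\sum_bz_b\chi(b)\Big|^2 .
\end{equation}
Recall that $c_p(b)=p\mathbf 1_{p\mid b}-1$, and likewise for $\ell$. By \eqref{mellin} with
$D\mid\ell p$ and the convexity bound, the first term of \eqref{parsp} contributes
\[
\ll X^\ep\cL^{O(1)}B\sum_p\Theta(p)^2\ll\cL^{O(1)}X^{3/2+\ep}
\]
to $\cV$. In the second term, $\varkappa_pc_\ell(b)$ contributes
$O(X^\ep\Theta(\ell)^2BP^2)$ by \eqref{mellin} and \eqref{LS1}. This is acceptable because
$\Theta(\ell)^2\le\ell$. It remains to prove that, for each class $c$ and each sign,
\begin{equation}\label{goal1}
\sum_{p\equiv c\,(\ell)}\ \sums_{\substack{\chi\bmod p\\\chi(-1)=\pm1}}
\Big|\sum_{\psi\ne\psi_0}\varkappa_{c,\psi}\sum_b\beta_b\chi\psi(b)\Big|^2\ll X^\ep BP^2 .
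\end{equation}

We apply Mellin inversion and \eqref{FE} to the sum over $b$, noting that
$\varepsilon_{\chi\psi}=\varepsilon_\chi\varepsilon_\psi\chi(\ell)\psi(c)$. Moving the
contour far to the left truncates the dual sum at $M=X^\ep Q^3/B$, with a negligible error.
Here $X^{1/2}\ll M\le\cL^{3/2}X^{1/2+\ep}$. We then move the contour to
$\Re s=\frac{11}{20}$. The sum over $\psi$ and $b$ in \eqref{goal1} becomes
\[
\ll X^{-10}+X^\ep B^{1/2}\int_{(11/20)}|\widetilde w_2(s)|\,
\Big|\sum_{n\le M}\xi_n\bar\chi(n)\Big|\,|ds|,
\]
where
\[
\xi_n=M^{-1/20}\,\overline{\lambda(n)}\,n^{s-1}\sigma(n),\qquad
\sigma(n)=\sum_{\psi\ne\psi_0}\varkappa_{c,\psi}\varepsilon_\psi^3\psi(c)^3
\gamma_{\pm\psi(-1)}(s)\bar\psi(n).
\]
The sequence $\xi$ does not depend on $p$ or $\chi$.

The function $\sigma$ has period $\ell$ and vanishes at multiples of $\ell$, and
$\sum_{n\bmod\ell}|\sigma(n)|^2\ll\ell^2$. By partial summation from \eqref{RSAP} and Lemma
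\ref{miller},
\begin{equation}\label{xi}
\sum_{n\le M}|\xi_n|^2\ll\ell^2\Big(\frac1\ell+\frac{\ell^{O(1)}}{M^{1/10}}\Big)\ll\ell,
\qquad\sup_\theta|S_\xi(\theta)|\ll|s|\,\cL^{O(1)}M^{1/4+\ep}.
\end{equation}
By orthogonality and positivity,
\[
\sum_{p\equiv c\,(\ell)}\ \sum_{\chi\bmod p}\Big|\sum_n\xi_n\bar\chi(n)\Big|^2
\le2P\sum_{k\equiv c\,(\ell)}\Omega\Big(\frac kP\Big)
\sum_{n\equiv n'\,(k)}\xi_n\overline{\xi_{n'}} .
\]
By \eqref{xi}, the terms $n=n'$ give $O(P\cdot(P/\ell)\cdot\ell)=O(P^2)$. For the other terms
we use Lemma \ref{switch} with $\mathfrak m=\ell$, $N=M$ and $P'=P$. They give
\[
\ll M\sup_\theta|S_\xi(\theta)|^2\ll|s|^2\cL^{O(1)}X^{3/4+\ep}\ll|s|^2P^2 .
\]
As $\widetilde w_2$ decays rapidly, this proves \eqref{goal1}.\qed

\subsection{Proof of Proposition \ref{variance} for (K2)}
This time we dualize $a$. Poisson summation gives
\[
\sums_{j\bmod\ell}u_p(j)S_K\Big(\frac xp+\frac j\ell\Big)
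=A\sum_{\substack{v,b\\v\equiv bx\ell\,(p)}}\widehat w_1\Big(-\frac{Av}{\ell p}\Big)
\beta_b\,\sigma_p(v,b),\qquad
\sigma_c(v,b)=\sums_{\substack{j\bmod\ell\\v\equiv bjc\,(\ell)}}u_c(j).
\]
If $\ell\nmid v$ then $|\sigma_c(v,b)|\le1$. If $\ell\mid v$ then
$\sigma_c(v,b)=\mathbf 1_{\ell\mid b}\sum_ju_c(j)$.

The term $v=0$ requires $\ell p\mid b$. By \eqref{mellin} and \eqref{RS3} it contributes
\[
\ll X^\ep A^2B\sum_p\Theta(\ell p)^2\ll\cL^{O(1)}X^{15/8+\ep}
\]
to $\cV$. The terms with $|v|>U:=X^\ep Q/A$ are negligible. Putting $E_0=\cL UB/P$, we have
\begin{equation}\label{sizes}
U\le\cL X^{3/16+\ep}<P/\ell,\qquad E_0\ll\cL^2X^{3/8+\ep}.
\end{equation}
We separate $v$ from $p$ by writing
\[
\widehat w_1\Big(-\frac{Av}{\ell p}\Big)
=\frac pP\int_{1/4}^2w_1\Big(\frac{yp}P\Big)e\Big(\frac{yAv}{\ell P}\Big)dy .
\]

We treat the terms with $\ell\nmid v$ and $\ell\mid v$ separately, and in the latter we
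replace $(v,b)$ by $(\ell v,\ell b)$. For $p\equiv c\pmod\ell$ this leaves two arrays
\[
z(v,b)=e(\vartheta v)\,\beta_{\ell^\iota b}\,\sigma(v,b),\qquad
0<|v|\le U/\ell^\iota,\quad\iota\in\{0,1\},
\]
with $\vartheta\in\R$, which do not depend on $p$. For $\iota=0$ we have
$\sigma=\sigma_c\mathbf 1_{\ell\nmid v}$, and for $\iota=1$ the function $\sigma$ is a
constant of modulus at most $2\sqrt\ell$. The congruence $v\equiv bx\ell$ says that
$b\equiv yv\pmod p$ with $y=\overline{x\ell}$. By positivity it is enough to show that
\begin{equation}\label{goal2}
\mathcal W:=\sum_{k\equiv c\,(\ell)}\Omega\Big(\frac kP\Big)\sum_{y\bmod k}
\Big|\sum_{b\equiv yv\,(k)}z(v,b)\Big|^2\ll X^\ep\frac{PUB}\ell .
\end{equation}
Indeed, summing this over $c$ and multiplying by $A^2$ gives $O(X^\ep\cL P^2AB)$, as required.

Open the square, with variables $(v,b)$ and $(v',b')$. Put $\Delta=(v,v')$, $v=\Delta v_1$ and
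$v'=\Delta v_1'$. Extending $(v_1,v_1')$ to a basis of $\Z^2$ shows that the number of $y$
modulo $k$ with $b\equiv yv$ and $b'\equiv yv'$ is
\begin{equation}\label{kernel}
(\Delta,k)\,\mathbf 1_{(\Delta,k)\mid(b,b')}\,\mathbf 1_{k\mid bv_1'-b'v_1}.
\end{equation}

\smallskip\noindent\emph{The terms with $bv'=b'v$.}
Since $\Delta\le U<P/\ell$, we have
$\sum_{k\equiv c\,(\ell)}\Omega(k/P)(\Delta,k)\ll X^\ep P/\ell$. Each pair $(b,v')$ determines
$O(X^\ep)$ pairs $(b',v)$, and $|\sigma|^2\le4\ell^\iota$. So these terms contribute
\[
\ll X^\ep\frac P\ell\cdot\ell^\iota\cdot\frac U{\ell^\iota}\sum_b|\beta_b|^2
\ll X^\ep\frac{PUB}\ell .
\]

\smallskip\noindent\emph{The terms with $bv'\ne b'v$.}
By M\"obius inversion,
\[
(\Delta,k)\,\mathbf 1_{(\Delta,k)\mid(b,b')}
=\sum_{d\mid(\Delta,k)}\ \sum_{D\mid d}\mu(d/D)\,D\,\mathbf 1_{D\mid(b,b')} .
\]
Fix $v'$, the divisors $D\mid d\mid\Delta\mid v'$, and the class of $v$ modulo $\ell$. We may
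assume that $\ell\nmid d$, because $\ell\nmid k$. Write
\[
k=Dk_1,\qquad b=Db_1,\qquad b'=Db_1',\qquad n=b_1v_1',\qquad n'=b_1'v_1 .
\]
Then $k_1$ runs over one class modulo $\mathfrak m=\ell d/D$ with the weight
$\Omega(k_1/P')$, where $P'=P/D$. The remaining conditions are $n\equiv n'\pmod{k_1}$ and
$n\ne n'$.

If $\iota=0$, then $v_1$ and $v_1'$ lie in fixed reduced classes modulo $\ell$, so
$\sigma(v,b)\overline{\sigma(v',b')}$ is a function of $n$ and $n'$ modulo $\ell$. If
$\iota=1$ it is a constant. In both cases we expand it in additive characters modulo $\ell$.
This costs a factor $\cL^{O(1)}$, and the resulting twists do not affect $\cN$ because
$\ell\mid\mathfrak m$.

Lemma \ref{switch} now bounds the contribution by
$\cL^{O(1)}D\,\cN(T)^{1/2}\cN(T')^{1/2}$. Here $T$ and $T'$ are as in Lemma \ref{meansq}, with
$(U,B,D)$ replaced by
\[
\Big(\frac U{\ell^\iota\Delta},\ \frac B{\ell^\iota D},\ \ell^\iota D\Big).
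\]
For $T$ the sequence $\alpha$ is the indicator of the single point $v_1'$. For $T'$ it is
bounded by $1$, and it carries the phase $e(-\vartheta v)$, the class of $v$ and the condition
$(v_1,v_1')=1$. In the notation of that lemma, $N\le2UB/(\Delta D)$ and $E\ll E_0/D$. Since
$\Theta(D)^2\le D\le\Delta$, the contribution is
\[
\ll X^\ep\cL^{O(1)}D\,\Theta(D)^2\,\frac{UB}{\Delta D}\cdot\frac{E_0+E_0^{1/2}U}D
\Big(\frac\Delta{|v'|}\Big)^{1/2}
\ll X^\ep\cL^{O(1)}\frac{UB\,(E_0+E_0^{1/2}U)}{|v'|^{1/2}} .
\]
We sum over $v'$, its divisors and the class of $v$. By \eqref{sizes}, the total is
\[
\ll X^\ep\cL^{O(1)}U^{3/2}B\big(E_0+E_0^{1/2}U\big)
\ll\cL^{O(1)}UB\,X^{\frac3{32}+\frac38+\ep}
\ll\cL^{O(1)}X^{-\frac1{32}+\ep}PUB .
\]
For small $\eta$ this proves \eqref{goal2}. Proposition \ref{variance} follows, and with it
Theorem \ref{main}.\qed

\end{document}
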